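\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\s}[1]{{}^*\!#1}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{The isomorphism problem for virtually special cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isomorphism problem for groups that act properly and cocompactly on a CAT(0) cube complex with a finite-index subgroup acting specially. Torsion is allowed, and hyperplanes may cross their own translates. The algorithm also decides whether an isomorphism can match prescribed conjugacy classes of tuples.

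The proof rests on a shortening argument that is equivariant under finite extensions. It is made effective by running it in nonstandard models.
\end{abstract}

\maketitle

\section{Introduction}

The isomorphism problem for a class of groups asks for an algorithm that tells, from two finite presentations of groups in the class, whether the groups are isomorphic. The main positive results concern negative curvature. Sela \cite{Sela} and Dahmani--Groves \cite{DGr} treated torsion-free hyperbolic and toral relatively hyperbolic groups, and Dahmani--Guirardel \cite{DGu} treated hyperbolic groups with torsion. These solutions combine the study of automorphisms through $\R$--trees, as in \cite{RS}, with algorithms for solving equations.

In non-positive curvature, solutions are known for families with a preferred kind of presentation, such as right-angled Artin groups \cite{Droms} and Coxeter groups \cite{F2}. On the other hand, the problem is unsolvable for finitely presented subgroups of a suitable right-angled Artin group \cite{Bri}. The compact special groups of Haglund and Wise \cite{HW} lie in between. Fioravanti \cite{F1} found a shortening argument for them and deduced that their outer automorphism groups are finitely generated. That argument is not effective, and there are serious obstacles to applying it to finite extensions, as noted in \cite[Section~1]{F2}.

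Let $\mc V$ be the class of groups that act properly and cocompactly on a CAT(0) cube complex so that some finite-index subgroup acts \emph{specially}, that is, freely and with special quotient.

\begin{thmintro}\label{A}
The isomorphism problem is solvable in $\mc V$.
\end{thmintro}

The class $\mc V$ contains the fundamental groups of all compact virtually special cube complexes. It also contains right-angled Artin and Coxeter groups and their extensions by graph symmetries. It is closed under passing to finite-index subgroups and convex-cocompact subgroups. We prove a relative version, which includes the Whitehead orbit problem in every group of $\mc V$.

\begin{thmintro}\label{B}
There is an algorithm that takes finite presentations of groups $\G,\G'\in\mc V$, together with finite tuples $\mathbf u_1,\dots,\mathbf u_n$ in $\G$ and $\mathbf u_1',\dots,\mathbf u_n'$ in $\G'$. It decides whether some isomorphism $\G\to\G'$ carries each $\mathbf u_i$ to a conjugate of $\mathbf u'_i$.
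\end{thmintro}

\begin{corintro}\label{C}
One can decide whether two compact virtually special cube complexes are homotopy equivalent. One can decide whether a group in $\mc V$ is a right-angled Artin group, and whether it is a right-angled Coxeter group.
\end{corintro}

We stress three limitations. The whole group must act on the cube complex, so some groups with a special finite-index subgroup, such as the $(3,3,3)$ triangle group, are not covered. We obtain no complexity bound. Finally, we do not prove that outer automorphism groups of groups in $\mc V$ are finitely generated.

\smallskip
{\bf Shortening in a finite extension.}
Let $G\lhd\G$ be special of finite index. A long isomorphism degenerates to actions of $G$ on finitely many $\R$--trees. As in \cite{F1}, we use centralisers to find automorphisms, and we compare lengths lexicographically along a finite family of subgroups. However, $\G$ permutes the trees, and a splitting of $G$ may cross its $\G$--translates. We therefore build automorphisms of $\G$ from cocycles rather than from splittings. This works as long as translates that cross carry commuting subgroups. When they do not, we show that the crossing itself provides a way to shorten (Lemma~\ref{fake}).

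\smallskip
{\bf From shortening to an algorithm.}
We run the argument in an arbitrary model of a recursively axiomatised theory. The outcome is that, if the model believes two given groups to be isomorphic, then they are. By G\"odel's completeness theorem, non-isomorphism is then always provable, and one can search for a proof. Completeness has been used to make ultraproduct arguments effective in other contexts, notably in \cite{DS,DW}.

\smallskip
{\bf Structure of the paper.}
Section~\ref{s2} collects facts on special groups and sets up the models. Section~\ref{s3} analyses degenerations, and Section~\ref{s4} constructs automorphisms from them. Section~\ref{s5} proves the shortening theorem, from which Section~\ref{s6} deduces the main results. Appendix~\ref{app} treats splittings over finite groups.

\section{Special groups and nonstandard models}\label{s2}

\subsection{Special groups}

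Let $\G\in\mc V$ act on $X$, and let $G\lhd\G$ have finite index and act specially. Label each hyperplane by its $G$--orbit. By \cite{HW}, $G$ embeds in a right-angled Artin group $\mc A$ generated by the labels, and $X$ embeds convexly in the universal cover $\mc X$ of the Salvetti complex. The $\G$--action extends to $\mc X$; it normalises $\mc A$ and permutes the labels. We use the combinatorial metric $d$. For a label $v$, let $T^v$ be the tree dual to the hyperplanes labelled $v$.

A \emph{stratum} is a coset $x\mc A_\Delta$, and its stabiliser $P$ in $\mc A$ is \emph{parabolic}. The normaliser of $P$ in $\mc A$ is $P\times P^\perp$, with $P^\perp$ parabolic. We write $P(Y)$ for the smallest parabolic subgroup containing a set $Y$. A \emph{root} is an element $u$, not a proper power, with $P(u)$ directly indecomposable. The \emph{parabolic subgroups of $G$} are the groups $G\cap P$. A \emph{centraliser} in $G$ is a subgroup $Z_G(Y)$. We use the following standard facts; see \cite{Ser} and \cite[Section~2.1]{F1}.

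\begin{enumerate}
\item[(S1)] Each $g\in\mc A\setminus\{1\}$ is a product of powers of commuting roots with disjoint labels, the \emph{roots of $g$}. If $g$ is hyperbolic in $T^v$, the root involving $v$ is its \emph{$v$--root}. An element commutes with $g$ exactly when it commutes with these roots. The centraliser of a root $u$ is $\langle u\rangle\times P(u)^\perp$, and we call the projection to $\langle u\rangle\cong\Z$ the \emph{$u$--coordinate}. Every centraliser in $\mc A$ has the form $\langle u_1\rangle\times\dots\times\langle u_m\rangle\times P$, with $P(u_1)\times\dots\times P(u_m)\times P$ parabolic. Moreover, $g^n=h^n$ with $n\ne0$ implies $g=h$, and virtually nilpotent subgroups of $\mc A$ are abelian.
\item[(S2)] Let $q$ be the number of $G$--orbits of vertices of $X$. Then $G\cap P$ has at most $q$ orbits on the vertices of $X$ in any stratum of $P$. Each root of an element of $G$ has a $k$--th power in $G$ for some $1\le k\le q$.
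\item[(S3)] $G$ has finitely many conjugacy classes of parabolic subgroups, and their centralisers are parabolic. Centralisers in $G$ are convex-cocompact, and chains of them have bounded length. The normaliser of a centraliser $C$ is convex-cocompact and contains $C\times(G\cap P(C)^\perp)$ with finite index.
\item[(S4)] For $g\in\mc A$, the set $\Min(g)$ of least displaced vertices is convex, and $d(x,gx)-2d(x,\Min(g))$ is independent of $x$. The intersection of a parabolic $P'$ with $p\mc A_\Delta p^{-1}$ has the form $w\mc A_\Theta w^{-1}$, where $w$ is the gate of $p$ on any given stratum of $P'$.
\end{enumerate}

Call a centraliser $K\le G$ \emph{stiff} if no centraliser $K_1\lhd K$ has $K/K_1\cong\Z$. This is modelled on the extra-salient subgroups of \cite{F1}.

\begin{lem}\label{stiff}
Stiff centralisers are parabolic.
\end{lem}
\begin{proof}
Write $K=G\cap(\langle u_1\rangle\times\dots\times\langle u_m\rangle\times P)$, where each $u_i$ has a power in $G$. If some $G\cap P(u_i)$ is non-abelian, its centraliser meets $K$ in the kernel of the $u_i$--coordinate, so $K$ is not stiff. Otherwise, by (S2), every element of $G\cap(\prod P(u_i)\times P)$ commutes with all the $u_i$. So $K$ equals this parabolic subgroup.
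\end{proof}

\subsection{Nonstandard models}

Let $\mathsf T$ be Zermelo set theory with choice, together with finitely many further sentences true in $V_{\omega+\omega}$, namely the general results that we apply inside a model below. These do not depend on $\G$ or $\G'$. The theory $\mathsf T$ is recursively axiomatised, and its arithmetical consequences are true.

Fix an $\aleph_1$--saturated model $\mathfrak M$ of $\mathsf T$. Its objects are called \emph{internal}, and ordinary finite objects are called \emph{standard}. A true statement about one particular group may fail in $\mathfrak M$. However, if $\mathsf T$ proves an algorithm correct, then its output on a standard input is correct in $\mathfrak M$.

The action $\G\curvearrowright X$ is described by a finite group acting on the finite complex $X/G$. Interpreting these data in $\mathfrak M$ gives $\s\G\curvearrowright\s X$, with $\G\le\s\G$. For $K\le\G$ finitely generated, $\s K$ is the internal subgroup generated by a finite generating set of $K$. If $K$ is convex-cocompact, then $\s K$ has the same finite presentation as $K$, since local isometries are $\pi_1$--injective. Every homomorphism $\G\to\s\G$ extends to an internal endomorphism of $\s\G$. An endomorphism is \emph{inner on $K$} if it agrees on $K$ with an inner automorphism.

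\begin{lem}\label{transfer}
\begin{enumerate}
\item If $Y\subseteq\G$ is finite, then $Z_{\s\G}(Y)=\s{Z_\G(Y)}$, and likewise for $G$. Standard tuples that are conjugate in $\s\G$ are conjugate in $\G$. Finite subgroups of $\s\G$ are conjugate into $\G$.
\item Each parabolic subgroup of $\s G$ is conjugate to $\s P$ with $P\le G$ parabolic, and $N_{\s\G}(\s P)=\s{N_\G(P)}$.
\item If $\G$ is one-ended, then $\mathfrak M$ considers $\s\G$ one-ended.
\item For any subset $Y\subseteq\s G$, the set $C$ of elements of $G$ commuting with $Y$ is a centraliser in $G$, and $Y\subseteq\s{Z_G(C)}$.
\end{enumerate}
\end{lem}
\begin{proof}
Convexity of displacement functions and the pigeonhole principle give computable bounds on conjugators and on generators of centralisers \cite[Chapter~III.$\G$]{BH}. Finite subgroups fix points. This gives (1).

Up to conjugacy, parabolic subgroups are fundamental groups of components of subcomplexes of $X/G$ defined by sets of labels. The normaliser of $P$ is the stabiliser of a computable stratum. This gives (2).

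Free decomposability of torsion-free finitely presented groups with solvable word problem is decidable \cite{Tou}. With Stallings' theorem, applied to $G$, this gives (3).

For (4), choose a finite set $C_0\subseteq C$ with $Z_G(C_0)=Z_G(C)$. By (1), $Y\subseteq\s{Z_G(C)}$. Hence $Z_GZ_G(C)$ commutes with $Y$, and so equals $C$.
\end{proof}

\section{Structure of degenerations}\label{s3}

In Sections~\ref{s3}--\ref{s5} we fix $\G,\G'\in\mc V$ and an internal isomorphism $f\colon\s\G\to\s\G'$ with $f(\s G)=\s G'$. Let $\G$ act on $\s X'$ through $f$. Hyperplanes, labels and trees refer to $\s X'$ unless stated otherwise. For a subgroup $K$ with a fixed finite generating set $S$, put
\[ L_K(f):=\min_{x}\sum_{s\in S}d(x,sx). \]
We assume that $\lambda:=L_\G(f)$ is infinite, and we fix a vertex $o$ attaining it. A number is \emph{small} if it is less than $\lambda/n$ for all standard $n$. A \emph{hull vertex} is a vertex in the convex hull of a finite subset of $\G o$.

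Rescaling $T^v$ by $1/\lambda$ and taking standard parts gives an $\R$--tree. Let $T_v$ be its closed subtree spanned by the hull vertices. The group $G$ acts on each $T_v$, and $\G$ permutes these trees. A subgroup $K\le\G$ is \emph{elliptic} if $K\cap G$ fixes a point in every $T_v$.

\begin{lem}\label{base}
Let $K\le\G$ be finitely generated.
\begin{enumerate}
\item If $K\le G$, then $L_K(f)$ is attained at a hull vertex $x_K$ with the following property. Its image in each $T_v$ lies in $\Fix(K)$ or, if this is empty, in the closure of the minimal subtree of $K$.
\item If $K$ is elliptic, its generators move some hull vertex a small distance.
\end{enumerate}
\end{lem}
\begin{proof}
Gate-projection to a convex set meeting all the sets $\Min(f(s))$ does not increase the distance to any of them. By (S4), the minimum is thus attained in the convex hull of $o$ and the vertices $so$. Suppose that an arc separates the minimiser from the fixed set or minimal subtree in $T_v$. Projecting to the far side of a hyperplane in the middle of this arc strictly decreases the distance to some $\Min(f(s))$, a contradiction.

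For (2), take a vertex near the CAT(0) circumcentre of the translates of $x_{K\cap G}$ by representatives of $K/(K\cap G)$. Each generator preserves this finite set up to a small error.
\end{proof}

\subsection{Bridges}

The hyperplanes separating two hull vertices are partially ordered by nesting. An \emph{interval} $b$ consists of two such hyperplanes $e<e'$ and all those between them. It is dual to a geodesic in $\s X'$. The labels of $b$ determine a stratum containing this geodesic, and we let $J_b$ be its parabolic stabiliser. The elements of $\s{\mc A}$ preserving $e$ and $e'$ preserve all hyperplanes of $b$, and they form the group $J_b^\perp$.

An interval is \emph{long} if its cardinality is not small. A long interval is \emph{homogeneous} if all its long sub-intervals have the same set of labels. In that case, incomparable hyperplanes of $b$ differ in height by a small amount, so $b$ is parametrised by a real interval and it makes sense to speak of its \emph{interior} hyperplanes. We identify homogeneous intervals that differ in a small number of hyperplanes.

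Two homogeneous intervals \emph{overlap} if they share a long sub-interval; they then have the same $J$. They \emph{cross} if all interior hyperplanes of one are transverse to all those of the other; then $J_{b'}\le J_b^\perp$.

\begin{lem}\label{order}
Let $b,b'$ be non-overlapping homogeneous intervals separating the same two vertices. Then either they cross, or all interior hyperplanes of one precede all those of the other.
\end{lem}
\begin{proof}
Suppose that a hyperplane $k\notin b$ lies above an interior hyperplane of $b$. A maximal chain between the two leaves $b$ at some step $h_1<h_2$, and the labels of $h_1,h_2$ are equal or do not commute. So $h_2$ is comparable with every hyperplane of $b$ having the label of $h_1$, and it lies above them all because $h_2\notin b$. By homogeneity, $k$ lies above all interior hyperplanes of $b$. This observation and its mirror image show first that $b,b'$ share no interior hyperplane, and then that one comparable pair forces all pairs to be comparable.
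\end{proof}

A homogeneous interval is \emph{periodic} if its hyperplanes are skewered by a root $u$ of small translation length that has a power in $\s G'$. The set of all hyperplanes skewered by $u$ is then a \emph{line}. The root is unique up to inversion: two such roots lie in $J_b$, and their commutator lies in $J_b^\perp$. A homogeneous interval is \emph{aperiodic} if no long sub-interval is periodic.

A \emph{bridge} is a homogeneous interval that is periodic or aperiodic. Every long interval contains a bridge, and long sub-intervals of bridges are bridges. Every bridge has a sub-bridge separating $\g o$ from $\g so$, for some $\g\in\G$ and some generator $s$ of $\G$. Define
\[ Y_b:=\begin{cases}\s G'\cap J_b & b\text{ aperiodic,}\\ \s G'\cap\langle u\rangle & b\text{ periodic,}\end{cases}\qquad C_b:=\{g\in G\mid f(g)\text{ commutes with }Y_b\}. \]
By Lemma~\ref{transfer}(4), $C_b$ is a centraliser and
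\begin{equation}\label{Y}
f^{-1}(Y_b)\le\s{Z_G(C_b)}.
\end{equation}
If $b$ is periodic, then $C_b$ is the $G$--stabiliser of its line, and it acts by translations on the corresponding copy of $\R$. The line is \emph{active} if this action is nontrivial. The next lemma parallels \cite[Theorem~6.1]{F1}.

\begin{lem}\label{stab}
\begin{enumerate}
\item If $b$ is aperiodic, the centraliser of $Y_b$ in $\s G'$ lies in $J_b^\perp$. In particular, $Y_b$ is non-abelian.
\item If $b$ is not on an active line, then $C_b$ fixes $b$: it moves each interior hyperplane by a small amount along $b$.
\item If $g\in G$ fixes an arc of $T_v$, then $g\in C_b$ for every bridge $b$ lying between two $v$--hyperplanes interior to this arc.
\end{enumerate}
\end{lem}
\begin{proof}
Let $c\in\s G'$ commute with $Y_b$, and let $v$ label a non-small number of hyperplanes of $b$. By (S2), the displacement of $c$ in $T^v$ varies by at most $2q$ along $b$. So all but boundedly many $v$--edges of $b$ are either fixed by $c$ or on its axis. In the first case, $c\in J_b^\perp$ by homogeneity. In the second, $Y_b$ preserves the axis, and by (S2) some element of $Y_b$ translates along it by a standard nonzero amount. Its $v$--root then makes a sub-interval of $b$ periodic, a contradiction. This proves (1), and (2) follows.

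In (3), either $f(g)$ preserves both hyperplanes and lies in $J_b^\perp$, or it translates along $T^v$ by a small nonzero amount. In the latter case its $v$--root has infinitely many periods between the two hyperplanes, so $b$ is periodic with this root.
\end{proof}

Suppose that there are no active lines and that $g\in G$ is hyperbolic in $T_v$. Then the $v$--root of $f(g)$ is not small, so
\begin{equation}\label{discrete}
Z_G(g)\text{ acts on the axis of $g$ with discrete orbits.}
\end{equation}

\begin{lem}\label{both}
Let $K$ be $Z_G(C_b)$ for a bridge $b$, or a centraliser with $\s K$ stiff. If $K$ and $Z_G(K)$ are both non-elliptic in $T_w$, then the minimal subtree of $K$ is the image of an active line.
\end{lem}
\begin{proof}
Hyperbolic elements of $f(K)$ and $f(Z_G(K))$ commute, so they have the same $w$--root $u$. We must show that $u$ is small.

If $\s K$ is stiff, then $f(\s K)$ is parabolic by Lemma~\ref{stiff}, hence conjugate to a standard group. A power of $u$ lies in its centre, so $u$ has standard length.

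Now let $K=Z_G(C_b)$ and suppose that $u$ is not small. The $u$--coordinate then takes standard values on $f(K)$; let $K_1\lneq K$ be its kernel. The parabolic group $\s G'\cap P(u)$ is not cyclic, as $u$ is not standard. So $K_1$ consists of the elements of $K$ whose image commutes with this group, and $K_1$ is a centraliser. The group $Y_b$ commutes with $u$, and its $u$--coordinate vanishes: this follows from Lemma~\ref{stab}(1) if $b$ is aperiodic, and from smallness of its root otherwise. By \eqref{Y}, $f^{-1}(Y_b)\le\s K_1$. Hence $Z_G(K_1)\le C_b$ and $K\le K_1$, a contradiction.
\end{proof}

\section{Automorphisms from windows}\label{s4}

\begin{defn}
A \emph{window} is a set $U$ of bridges, closed under taking sub-bridges, such that:
\begin{enumerate}
\item[(W1)] bridges in distinct $\G$--translates of $U$ do not overlap;
\item[(W2)] no bridge of another translate lies between two bridges of $U$;
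\item[(W3)] distinct translates that contain crossing bridges lie in distinct $G$--orbits.
\end{enumerate}
Let $N\le\G$ be the stabiliser of $U$. A \emph{multiplier group} is an internal subgroup $M_U\le\s G$, normalised by $N$, that commutes with $M_{\g U}:=\g M_U\g^{-1}$ whenever $U$ and $\g U\neq U$ contain crossing bridges.
\end{defn}

Fix a window $U$. For a translate $V$ and hull vertices $x,y$, write $x\sim_Vy$ if no bridge of $V$ separates them. This is an equivalence relation. Let $d_V(x,y)$ be the total rescaled length of the bridges of $V$ separating $x$ from $y$. By (W1), $\sum_Vd_V(x,y)<\infty$.

Consider two translates that both separate $x$ from $y$ and contain no crossing bridges. By Lemma~\ref{order} and (W2), all separating bridges of one precede all those of the other. We say that the first translate \emph{precedes} the second.

Given three vertices $x,y,z$, call $V$ \emph{central} if they are pairwise inequivalent. A bridge cutting off $x$ from $y,z$ precedes or crosses every bridge cutting off $y$ from $x,z$. A central translate has bridges cutting off at least two of the three vertices. This has two consequences.
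\begin{enumerate}
\item[(T1)] Any two central translates contain crossing bridges. Otherwise they would both cut off some vertex, and each would precede the other on the way out of it.
\item[(T2)] Suppose that $x\not\sim_Vy\sim_Vz$. On the way from $x$ to $y$, the translate $V$ precedes each central translate and each translate cutting off only $y$, except those with which it has crossing bridges.
\end{enumerate}

Let $\mc K$ be a simply connected simplicial $2$--complex on which $\G$ acts cocompactly, and freely on vertices, with an equivariant map from its vertices to the hull vertices. A \emph{piece} is a pair $(xy,V)$, where $xy$ is an edge of $\mc K$ and $x\not\sim_Vy$. Two pieces with the same $V$ are \emph{adjacent} if their edges lie in a common triangle. Using Rips complexes, we can choose $\mc K$ to contain any finite set of edges. We can also make finitely many given pieces for $U$, called \emph{seeds}, lie in one component of the adjacency relation. Let $\mc P$ be the union of the $\G$--translates of that component.

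\begin{lem}
The set $\mc P$ is finite modulo $\G$.
\end{lem}
\begin{proof}
By (T1) and (W3), each triangle has at most $[\G:G]$ central translates. Adjacency preserves the value of $d_V$ when $V$ is not central. So $d_V$ takes finitely many values on $\mc P$. Since $\sum_Vd_V<\infty$ on each edge, the lemma follows.
\end{proof}

Thus $\mc P$ involves finitely many $N$--orbits of classes of $\sim_U$. Let $M_U$ be a multiplier group. A \emph{cocycle} assigns to pairs of these classes elements $h(a,a')\in M_U$ with
\[ h(a,a')h(a',a'')=h(a,a''),\qquad h(na,na')=nh(a,a')n^{-1}\quad(n\in N). \]
Transport $h$ to the translates of $U$. For an oriented edge $xy$, let $c(x,y)$ be the product of the values of $h$ over the pieces of $\mc P$ on $xy$, in an order compatible with precedence. Such an order exists: pick a separating hyperplane in each translate and extend their partial order. The product does not depend on the order, because translates that are not ordered have commuting multiplier groups.

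For a triangle $xyz$, (T1) and (T2) give
\begin{equation}\label{tripod}
c(x,y)=c_x\,m_{xy}\,c_y^{-1}.
\end{equation}
Here $c_x$ is the contribution of the translates cutting off only $x$, which is the same on $xy$ and on $xz$. The factor $m_{xy}$ comes from the central translates, and $m_{xy}m_{yz}=m_{xz}$. Hence $c$ is trivial around triangles and extends to all pairs of vertices of $\mc K$. Choosing a base vertex $x_0$, we obtain a homomorphism
\[ \delta\colon\G\to\s\G,\qquad\delta(g):=c(x_0,gx_0)\,g, \]
and so an internal endomorphism of $\s\G$ that maps $\s G$ into itself. Changing $x_0$ changes $\delta$ by an inner automorphism. In particular, $\delta$ is inner on a subgroup if there is a vertex $x$ such that the edges from $x$ to $sx$ carry no pieces, for all generators $s$ of the subgroup.

The \emph{marker} of a piece $(xy,V)\in\mc P$ is the conjugate of $M_V$ by $c(x_0,x)p$, where $p$ is the part of the product $c(x,y)$ that comes before $V$.

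\begin{prop}\label{auto}
If one marker lies in the image of $\delta$, then $\delta$ is an automorphism.
\end{prop}
\begin{proof}
By \eqref{tripod}, the marker does not depend on the orientation of the edge, and adjacent pieces have the same marker. Translating a piece by $\g$ conjugates its marker by $\delta(\g)$. So all markers lie in the image. As we form $c(x_0,x)$ along an edge path, each new factor multiplies the current product on the left by an element of a marker. Thus $c(x_0,gx_0)$ lies in the image, and so does $g$. Finally, $\s\G$ is Hopfian in $\mathfrak M$, being finitely generated and residually finite.
\end{proof}

\section{Shortening a degeneration}\label{s5}

Let $\mathfrak H$ be the set of centralisers $K\le G$ with $\s K$ stiff. These are stiff, so by Lemma~\ref{stiff} they fall into finitely many conjugacy classes. Choose representatives $K_1,\dots,K_r$ of the $\G$--conjugacy classes, so that $i\le j$ whenever $K_i$ is conjugate into $K_j$. Following the strategy of \cite{F1}, we order the tuples
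\[ \mathbf L(f):=\big(L_{K_1}(f),\dots,L_{K_r}(f),L_\G(f)\big) \]
lexicographically.

\begin{thm}\label{short}
Suppose that $L_\G(f)$ is infinite, and let $\mc F$ be a finite family of finitely generated elliptic subgroups of $\G$. Then there is an internal automorphism $\delta$ of $\s\G$, inner on each member of $\mc F$, with $\mathbf L(f\delta)<\mathbf L(f)$.
\end{thm}

We say that $f$ \emph{can be shortened} if this conclusion holds. We always take $\mc K$ to contain the edges from $x$ to $sx$, where $s$ runs over the generators of $\G$, of some $K_i$, or of a member of $\mc F$. Here $x$ is $o$, or the vertex given by Lemma~\ref{base}. The edges coming from $\mc F$ carry no pieces, so $\delta$ is always inner on $\mc F$.

\subsection{Two ways to shorten}

\begin{lem}[Deleting]\label{delete}
Suppose that $\delta$ is an automorphism and that every nontrivial value $h$ of the cocycle on a piece $(xy,V)\in\mc P$ has the following form. The element $f(h)$ takes a vertex $p'$ to a vertex $p$. All hyperplanes separating $p$ from $p'$ are interior to one bridge of $V$ separating $x$ from $y$, and they have $p$ on the side of $x$. Suppose also that some edge from $o$ to $so$ carries a nontrivial value. Then $f$ can be shortened.
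\end{lem}
\begin{proof}
Fix an edge $xy$. The hyperplanes separating $p$ from $p'$ form an order-convex set, and by Lemma~\ref{order} these sets are pairwise ordered or crossing. So some geodesic from $x$ to $y$ contains each of them as a consecutive subpath, parallel to $[p,p']$. Deleting the corresponding subwords gives a path from $x$ to $f(c(x,y))y$. Thus no entry of $\mathbf L$ increases, and $L_\G$ decreases.
\end{proof}

\begin{lem}[Replacing]\label{replace}
Let $K\in\mathfrak H$ be non-elliptic. Let $U$ be a window with stabiliser $N=N_\G(K)$ and multiplier group $\s K$. Suppose that $C_b=Z_G(K)$ for all $b\in U$, and that $U$ contains every bridge separating $x_K$ from $sx_K$, for each generator $s$ of $K$. Then there is a finite family $\mc E$ of stabilisers in $N$ of classes of $\sim_U$ such that $f$ can be shortened whenever $\s N$ has an internal automorphism $\theta$ with the following properties:
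\begin{enumerate}
\item $\theta(n)n^{-1}\in\s K$ for all $n\in\s N$;
\item on each member of $\mc E$, the map $\theta$ is conjugation by an element of $\s K$;
\item $L_K(f\theta)<L_K(f)$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $K=K_j$. Take as seeds the pieces on the edges from $x_K$ to $sx_K$. Let $\mc E$ consist of the stabilisers of representatives $a$ of the orbits of classes involved in $\mc P$. Choose $n_a\in\s K$ as in (2), and put $n_{ga}:=\theta(g)n_ag^{-1}\in\s K$ for $g\in N$. Then $h(a,a'):=n_a^{-1}n_{a'}$ is a cocycle.

Take $x_0=x_K$, and let $a$ be its class. For each generator $s$ of $K$ we have $\delta(s)=n_a^{-1}\theta(s)n_a$. So the marker of a seed is $\s K=\delta(\s K)$. Thus $\delta$ is an automorphism, and it decreases $L_K$.

It remains to show that $\delta$ is inner on $K_i$ for $i<j$. If not, then for some conjugate $K'$ of $K_i$, a bridge $b\in U$ projects to an arc in the minimal subtree of $K'$ in some $T_w$. If $Z_G(K')$ is elliptic in $T_w$, it fixes this arc. Otherwise, by Lemma~\ref{both}, it preserves an active line containing a sub-bridge of $b$. In both cases $Z_G(K')\le C_b=Z_G(K)$. Hence $K\le K'$, contradicting $i<j$.
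\end{proof}

\subsection{Active lines}

\begin{prop}\label{lines}
If there is an active line, then $f$ can be shortened.
\end{prop}
\begin{proof}
Choose an active line $\alpha$ whose $G$--stabiliser $D$ is maximal. The group $A:=Z_G(D)$ preserves the axis of $D$, so it is the centre of $D$. Let $u$ be the root of $\alpha$, let $u^k\in\s G'$ with $k$ standard, and put $a_0:=f^{-1}(u^k)$. By \eqref{Y}, $a_0\in\s A$.

The group $A$ lies in a product of cyclic groups generated by commuting roots, on the side of $G$. By (S1), the centraliser of an element of $\s A$ depends only on which coordinates vanish. So it is standard, and $Z_{\s G}(a_0)=\s D$.

\smallskip
{\bf Case 1.} \emph{$A$ is elliptic.}
The bridges on $\alpha$ form a window $U$, with multiplier group $\langle a_0\rangle$. Its classes are points of $\R$, on which $N$ acts isometrically. Take two seeds: an edge from $x_D$ to $gx_D$, where $g\in D$ translates along $\alpha$, and a translate of an edge from $o$ to $so$.

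Signed distance is a real-valued cocycle on finitely many $N$--orbits of classes, twisted by the orientation character of $N$. Such cocycles form a finite-dimensional vector space defined over $\mathbb Q$. So there is an integer-valued cocycle $m$ with the same sign as signed distance on every piece of $\mc P$. Put $h:=a_0^{-m}$.

Take $x_0=x_D$, and include in $\mc K$ the edges given by the generators of $A$. These generators move $x_D$ a small distance, so $\delta$ fixes $\s A$ pointwise. Every bridge on the first seed is fixed by $A$, so its multiplier commutes with $a_0$. The marker of this seed is therefore $\langle a_0\rangle$, and $\delta$ is an automorphism. Since $u$ is small, Lemma~\ref{delete} applies.

\smallskip
{\bf Case 2.} \emph{$A$ is not elliptic.}
By Lemma~\ref{both} and maximality of $D$, the axes of $A$ in the trees $T_w$ are images of active lines with stabiliser $D$. We may assume that $\alpha$ is one of them.

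First, $\s A$ is stiff. A co-cyclic centraliser in $\s A$ is cut out by coordinates, so it is $\s A_1$ for a standard centraliser $A_1$. As $A_1\ne A$, some $g\notin D$ commutes with $A_1$. So the $u$--coordinate vanishes on $f(A_1)$. It takes the value $k$ on $f(a_0)$, hence a standard value on a generator of $A/A_1$. Then $A$ does not translate along $\alpha$, a contradiction. Thus $A\in\mathfrak H$, and after conjugating we have $f(\s A)=\s A'$ with $A'$ standard.

Let $U$ consist of the bridges on the axes of $A$, and let $N=N_\G(A)$. Suppose that $\alpha$ crosses a line of $\g U$, with root $u'$. Then a power of $f^{-1}(u')$ lies in $Z_{\s G}(a_0)=\s D$, so it commutes with $A$. Hence $A\le\g D\g^{-1}$, and $A$ commutes with $\g A\g^{-1}$. For $\g\in G$ this forces $\g\in N$, by (S1). So Lemma~\ref{replace} applies with $K=A$.

Let $D_0$ be the kernel of the action of $D$ on these lines. Put $A_0=A\cap D_0$, $B=A/A_0$ and $\Phi=N/D$, a finite group. Each $E\in\mc E$ has $E\cap D\le D_0$. We write $A$ additively. Choose a $\Phi$--map $\pi\colon D/D_0\to B$ that is multiplication by some $m_1\geq1$ on $B$, and put $m=m_1|\Phi|^2$.

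Let $\beta$ be an internal $\Phi$--automorphism of $\s A$ that fixes $\s A_0$ and is congruent to $1$ modulo $m$. Apply the transfer to $\frac1m(\beta-1)\pi$ and multiply by $|\Phi|$. This gives a $1$--cocycle $\eta\colon\s N/\s D_0\to\s A$ that restricts to $\beta-1$ on $\s A$ and is a coboundary on finite subgroups. So $\theta(n):=\eta(n)n$ satisfies (1) and (2) of Lemma~\ref{replace}. It remains to choose $\beta$ with $f\beta$ small.

Give $A'$ a $\Phi$--invariant Euclidean norm. The lattice $\s A'/f(\s A_0)$ is generated by vectors of bounded norm, so it has a Minkowski-reduced basis of bounded norm. By Minkowski's finiteness theorem, $\Phi$ acts in this basis by standard matrices. Isomorphism of $\Phi$--lattices is decidable, and generators of their automorphism groups are computable \cite{GS}. Hence there is a $\Phi$--automorphism $\bar\beta$ of $\s B$ whose composition with $f$ has bounded norm in this quotient. After composing with a standard automorphism, we may assume that $\bar\beta\equiv1$ modulo $m|\Phi|$.

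Choose a $\Phi$--map $\sigma\colon B\to A$ lifting multiplication by $|\Phi|$, and put $\beta_1(a)=a+\sigma\big((\bar\beta-1)\bar a/|\Phi|\big)$. The component of $f\beta_1\sigma$ orthogonal to $f(\s A_0)$ is bounded. By subtracting from $\beta_1$ an element of $m\Hom_\Phi(\s B,\s A_0)$, we make the other component equal to $f$ composed with a bounded map. Since $A_0$ is elliptic, the resulting $\beta$ has $f\beta$ small.
\end{proof}

\subsection{Elliptic multipliers}

From now on there are no active lines. Let $C$ be maximal among the groups $C_b$, and put $H:=Z_G(C)$. By Lemma~\ref{stab}(3),
\begin{equation}\label{max}
\text{every arc of a tree $T_v$ that is fixed by $C$ has $G$--stabiliser exactly $C$.}
\end{equation}
By Lemma~\ref{both}, $H$ is elliptic in each tree in which $C$ is not.

For a bridge $b$, consider the carriers of the hyperplanes of $b$ at small distance from a given interior one. They project to a connected $C_b$--invariant subset of each $T_w$, which we call a \emph{shadow} of $b$.

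Let $E\le H$ be finitely generated and elliptic, and put $x=x_{EC}$. The generators of $E$ move $x$ a small distance. If $C_b=C$ and a bridge $b_1$ separates $x$ from $b$, then
\begin{equation}\label{between}
C_{b_1}=C.
\end{equation}
Indeed, in some $T_w$ the bridge $b_1$ gives an arc separating $x$ from a shadow of $b$. This is impossible if $C$ is non-elliptic in $T_w$, since $x$ then lies in the closure of the minimal subtree. So $C$ fixes $x$ and a point beyond the arc, and hence fixes the arc.

\begin{prop}\label{pump}
Let $E$ and $x$ be as above, and let $b$ be a bridge with $C_b=C$. Suppose that:
\begin{enumerate}
\item no $g\in G$ such that $g$ normalises $C$ and $f(g)$ normalises $J_b$ is hyperbolic in $T_v$ for a label $v$ of $b$;
\item every element of $f^{-1}(Y_{b_1})$ has a nontrivial power in $\s E$, for $b_1=b$ and for every bridge $b_1$ separating $x$ from a sub-bridge of $b$.
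\end{enumerate}
Then $f$ can be shortened. In particular, $f$ can be shortened if $H$ is elliptic.
\end{prop}
\begin{proof}
Shrinking $b$, we may assume that it separates $\g_0o$ from $\g_0so$ for some $\g_0\in\G$ and some generator $s$, and that $x$ lies on one side of it.

By (1) and \eqref{max}, the elements considered in (1) fix a common point of $\Fix(C)\subseteq T_v$. Modulo $C$, they act freely on the directions of $\Fix(C)$ at this point. It follows that the elements $\g\in\G$ such that $\g b$ overlaps $b$ form finitely many cosets of $C$. They induce finitely many partial isometries of the real interval parametrising $b$. Shrinking $b$ around a generic point, we arrange that each such $\g$ fixes $b$. The sub-bridges of $b$ then form a window $U$, whose stabiliser $N$ contains $C$ with finite index.

Take as seeds the edge from $\g_0o$ to $\g_0so$, and an edge from $x$ to the far side of $b$. Include in $\mc K$ the edges at $x$ given by the generators of $E$. Choose a sub-bridge $b_0$ whose parameter interval avoids the finitely many classes involved in $\mc P$.

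We claim that some $y\in Y_b$ commutes with $f(N)$ and takes a vertex $p$ to a later vertex $p'$, across interior hyperplanes of $b_0$ only. If $b$ is periodic, a power of its root will do. Otherwise $N$ acts on the stratum of $J_b$, up to parallelism, through the finite group $N/C$. For an interior hyperplane $e$ of $b_0$, let $p(e)$ be the vertex reached from the start of $b$ by crossing the hyperplanes in $Ne$ and all those below them. Take an earlier hyperplane $e_0$ at non-small distance from $e$. Then $p(e)$ is the unique vertex beyond $Ne$ that is closest to the region before $Ne_0$, by homogeneity. So $N$ fixes $p(e)$. By (S2), some $y\in Y_b$ takes a vertex $p(e)$ to a later vertex $p(e')$. This element commutes with $f(N)$, because $J_b$ acts freely on its stratum.

The group $\langle f^{-1}(y)\rangle$ is a multiplier group for $U$. Let $h$ be $f^{-1}(y)^{-1}$ on pairs of classes that cross $b_0$ forwards, its inverse on pairs that cross backwards, and trivial otherwise. With $x_0=x$, the map $\delta$ fixes $\s E$ pointwise. By (2) and uniqueness of roots, it also fixes the multipliers of $U$ and of the translates that come before $U$ on the second seed. So the marker of this seed lies in the image of $\delta$. We conclude by Proposition~\ref{auto} and Lemma~\ref{delete}.

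If $H$ is elliptic, take $E=H$. Then (1) holds because $CH$ has finite index in $N_G(C)$, and (2) follows from \eqref{Y} and \eqref{between}.
\end{proof}

\subsection{Non-elliptic multipliers}

We now assume that $H$ is not elliptic. In each tree $T_v$ where $H$ is non-elliptic, $C$ fixes its minimal subtree, and the $H$--stabilisers of arcs in this subtree are central in $H$.

This action of $H$ is irreducible. Otherwise $H$ would be virtually nilpotent, hence abelian. A bridge $b$ on its axis would then have $Y_b$ abelian by \eqref{Y}, so it would be periodic by Lemma~\ref{stab}(1). Its root would commute with $f(H)$, and its line would be active.

Thus $[H,H]$ contains two hyperbolic elements with distinct axes, and by \eqref{max} their common centraliser is $C$. A co-cyclic centraliser in $\s H$ contains these elements, so it contains $Z_{\s G}(\s C)=\s H$. Hence $\s H$ is stiff and $H\in\mathfrak H$.

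Put $N=N_\G(C)=N_\G(H)$. By (S3) and Lemma~\ref{transfer}(2), after conjugating $f$ we have $f(\s C)=\s C'$ and $f(\s N)=\s N'$, with $C'$ a standard parabolic subgroup. Put $P_1=P(C')$ and $P_2=P_1^\perp$. The stratum of $P_1\times P_2$ meets $X'$ in a product $Z_1\times Z_2$.

Let $U$ be the set of bridges whose hyperplanes cross $\s Z_2$. They all have $C_b=C$, so $U$ satisfies (W1) and has stabiliser $N$. It satisfies (W2) by convexity. The projection of $f(H)$ to $P_1$ is abelian, so by irreducibility $H$ is elliptic in the trees labelled by $P_1$. Hence $U$ contains all bridges separating $x_H$ from $sx_H$.

\begin{lem}\label{perp}
Let $b\in U$. Suppose that $g\in N\cap G$ is hyperbolic in $T_w$ for a label $w$ of $b$, and that $f(g)$ normalises $J_b$. Then $\s G'\cap J_b^\perp\le\s C'$.
\end{lem}
\begin{proof}
By (S3), we may assume that $g\in P(C)^\perp$, on the side of $G$. By \eqref{discrete} and \eqref{max}, $Z_G(g)/C\cong\Z$. The $w$--root $j$ of $f(g)$ lies in $J_b$. Let $j^k\in\s G'$. Then $f^{-1}(j^k)$ lies in $\s{Z_G(g)}\setminus\s C$, so one of its powers is $g^mc$ with $m\ne0$ and $c\in\s C$. By (S1), its centraliser lies in $\s{Z_G(g)}$. So $\s G'\cap J_b^\perp$ lies in the kernel of the $j$--coordinate on $f(\s{Z_G(g)})$, and this kernel is $\s C'$.
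\end{proof}

The next lemma deals with translates that cross without commuting.

\begin{lem}\label{fake}
Suppose that $b\in U$ crosses $b'\in\g U$, where $\g\notin N$. If $H$ does not commute with $H^\g:=\g H\g^{-1}$, then $f$ can be shortened.
\end{lem}
\begin{proof}
Write $C^\g=\g C\g^{-1}$. We have $Y_{b'}\not\le\s C'$, as otherwise $H\le C_{b'}=C^\g$. Since $Y_{b'}\le J_b^\perp$, Lemma~\ref{perp} gives hypothesis (1) of Proposition~\ref{pump}. We construct $E$ and verify hypothesis (2).

\smallskip
{\bf Step 1.} \emph{Construction of $E$.}
In this step we work in $X$. The groups $H$ and $H^\g$ are parabolic; put $K_0=H\cap H^\g$. Intersect $X$ with strata for $H$ and $H^\g$, and consider the gate image of the first intersection in the second. The group $K_0$ acts cocompactly on it. So the subgroups $G\cap w\mc A_\Theta w^{-1}$ of $H^\g$ with $w$ in this image fall into finitely many $K_0$--conjugacy classes. Let $R_1,\dots,R_m$ represent those not contained in $C$, and put
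\[ E:=\langle K_0,Z_H(R_1),\dots,Z_H(R_m)\rangle. \]

We claim that, if $h\in\s H$ commutes with some $h'\in\s H^\g\setminus\s C$, then a power of $h$ lies in $\s E$. By (S1) and (S2), we may assume that $h$ and $h'$ are powers of roots. If the roots agree, then $h\in\s K_0$. Otherwise $h'$ lies in $\s H^\g\cap P(h)^\perp$. Apply (S4), with $p\in\Min(h)$ in the stratum for $H$. It shows that this intersection is $\s K_0$--conjugate to some $\s R_i$. It commutes with $h$, so $h\in\s E$.

\smallskip
{\bf Step 2.} \emph{$E$ is elliptic.}
The group $H$ is elliptic in $T_w$ unless $\Fix(C)$ contains an arc, so assume that it does. Let $\Sigma\subseteq T_w$ be $\Fix(C^\g)$ or, if this is empty, the minimal subtree of $C^\g$. Then $\Sigma$ shares no arc with $\Fix(C)$. In the first case this is because $C^\g\ne C$. In the second, $H^\g$ fixes $\Sigma$ pointwise and $H^\g\not\le C$. So $\Sigma$ projects to a single point $p_w\in\Fix(C)$, which is fixed by $K_0$.

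Take $r\in R_i\setminus C$. The axis or fixed set of $r$ meets $\Sigma$, and it shares no arc with $\Fix(C)$. So it also projects to $p_w$, and $Z_H(r)$ fixes $p_w$. Thus $E$ fixes $p_w$.

\smallskip
{\bf Step 3.} \emph{Hypothesis (2).}
Since $Y_b$ commutes with $Y_{b'}$, Step~1 gives the hypothesis for $b$. In particular $E\not\le C$, so $x=x_{EC}$ has image $p_w$ in the trees of Step~2.

Let $b_1$ separate $x$ from a sub-bridge of $b$. By \eqref{between}, it gives an arc in some $\Fix(C)\subseteq T_w$. Every shadow of $b'$ is $C^\g$--invariant, so it meets the same side of this arc as $p_w$. It also meets the other side, since $b'$ crosses $b$. So sub-bridges of $b'$ and $b_1$ cross, and $Y_{b_1}$ commutes with $Y_{b'}$. By \eqref{Y}, Step~1 applies again.
\end{proof}

We may now assume that $H$ commutes with $H^\g$ whenever $U$ and $\g U\ne U$ contain crossing bridges. This cannot happen for $\g\in G$, since $H$ is non-abelian. So $U$ is a window with multiplier group $\s H$. Let $\mc E$ be given by Lemma~\ref{replace}. The following proposition completes the proof of Theorem~\ref{short}.

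\begin{prop}\label{local}
There is an automorphism $\theta$ as in Lemma~\ref{replace}, with $K=H$.
\end{prop}
\begin{proof}
The groups $Q=N/C$ and $Q'=N'/C'$ lie in $\mc V$, and $Q'$ acts properly and cocompactly on $Z_2$. Let $\bar f\colon\s Q\to\s Q'$ be induced by $f$, and measure lengths in $\s Z_2$. We regard $\mc E$ as a family of subgroups of $Q$. The torsion-free normal subgroup $Q^0=(N\cap G)/C$ acts with trivial arc stabilisers on the trees $\Fix(C)\subseteq T_w$, for labels $w$ of $P_2$. The members of $\mc E$ are elliptic in these trees. By \eqref{discrete}, no subgroup $\Z^2\le Q^0$ contains a hyperbolic element.

By \cite{Lin}, $Q$ has a splitting $S$ over finite groups, relative to $\mc E$, whose vertex groups $Q_i$ have no further such splitting. Fix a standard $\varepsilon>0$.

\smallskip
{\bf Step 1.} \emph{Each $Q_i$ has a standard automorphism $\sigma_i$, inner on finite subgroups and on the conjugates of members of $\mc E$ in $Q_i$, with $L_{Q_i}(\bar f\sigma_i)\le\varepsilon\lambda$.}

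If $Q_i$ is elliptic, take the identity, arguing as in Lemma~\ref{base}(2). Suppose that it is not. By the relative Stallings theorem \cite{Swa}, $Q_i^0=Q_i\cap Q^0$ has no free splitting relative to $\mc E$.

We use \cite[Theorem~5.1]{Gui} in the following form. Let a finitely generated group act minimally and non-trivially on an $\R$--tree, with finite arc stabilisers of bounded order. Suppose that it has no splitting over a finite group relative to a given finite family of elliptic subgroups. Then the tree is a graph of actions whose non-degenerate vertex actions are axial or of Seifert type. Axial actions cannot occur here, since they need a non-elliptic $\Z^2$. So each minimal subtree of $Q_i^0$ is covered by trees of Seifert type, and these are indecomposable.

Apply Lemma~\ref{base} to the preimage of $Q_i^0$ in $G$, and project the resulting vertex to $\s Z_2$. Let $\mc Y$ be the rescaled limit of the convex hulls of finite subsets of its $Q_i$--orbit. We claim that no two bridges $b,b'$ in these hulls cross. Otherwise, shrink $b$ so that it gives an arc $\beta$ in a tree of Seifert type. By indecomposability, the stabiliser of this tree is generated by elements $g$ such that $g\beta\cap\beta$ contains an arc. These elements normalise $J_b$, so some hyperbolic element does. But $1\ne Y_{b'}\le P_2\cap J_b^\perp$, contradicting Lemma~\ref{perp}.

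Hyperplanes that split four vertices into pairs in different ways are transverse. So the claim shows that $\mc Y$ satisfies the four-point condition, and $\mc Y$ is an $\R$--tree. Its arc stabilisers in $Q_i$ meet $Q^0$ trivially. By the same theorem, its minimal subtree is a graph of actions of Seifert type. The edge groups are infinite, so each fixes a unique point in the adjacent vertex trees.

Fix a finite subset of a vertex group and a point of its tree. By \cite[Proposition~5.2]{RS} and \cite[Section~4.2]{RW}, an automorphism of the vertex group that is inner on point stabilisers makes this subset move the point arbitrarily little. We include generators of the incident edge groups in the subset, so the attaching points also come arbitrarily close to the chosen point. These automorphisms combine to an automorphism of $Q_i$, inner on elliptic subgroups, for which the generators have arbitrarily small displacement in $\mc Y$. This proves Step~1.

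\smallskip
{\bf Step 2.} \emph{Shortening $Q$.}
Extend the $\sigma_i$ to an automorphism $\sigma$ of $Q$. Proposition~\ref{fold} gives $\varphi$ with $L_Q(\bar f\sigma\varphi)\le\kappa\varepsilon\lambda$, where $\kappa$ is standard and independent of $\varepsilon$. The automorphism $\sigma\varphi$ is an internal product of finitely many standard automorphisms that are inner on $\mc E$.

\smallskip
{\bf Step 3.} \emph{Lifting to $N$.}
The group $H_0'=G'\cap P_2$ embeds in $Q'$ as a normal subgroup of finite index. Let $\rho\colon Q\to R:=Q'/H_0'$ be the standard homomorphism induced by $\bar f$. A \emph{marked} automorphism is an automorphism $\psi$ of $Q$ together with elements $q_E$ such that $\psi$ is conjugation by $q_E$ on each $E\in\mc E$. Marked automorphisms form a group. It acts on the right on the finite set $\Hom(Q,R)\times R^{\mc E}$ by
\[ (\rho_1,(r_E))\cdot\psi=(\rho_1\psi,(\rho_1(q_E)r_E)). \]
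By Step~2, $\sigma\varphi$ has a marking for which it keeps $(\rho,1)$ in its standard orbit. So there is a marked $\tau$, from a finite standard set independent of $\varepsilon$, such that $\psi=\sigma\varphi\tau$ fixes $(\rho,1)$. Thus $\rho\psi=\rho$ and $\rho(q_E)=1$, and $L_Q(\bar f\psi)$ is at most a fixed multiple of $\varepsilon\lambda$.

The group $N'$ is the fibre product of $Q'$ and $N'/H_0'$ over $R$. Define $\theta$ so that $f\theta$ agrees with $\bar f\psi$ in the first factor and with $f$ in the second. Then $\theta$ satisfies (1) and (2) of Lemma~\ref{replace}. It does not change the action of $H$ on $\s Z_1$. The displacement of $H$ on $\s Z_2$ was not small, so it decreases once $\varepsilon$ is small enough. This gives (3).
\end{proof}

\section{Proof of the main results}\label{s6}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
Enumerate finite group actions on compact special cube complexes, together with isomorphisms between presentations. This finds actions $\G\curvearrowright X$ and $\G'\curvearrowright X'$ as in Section~\ref{s2}. For a large $n$, let $G$ and $G'$ be the intersections of all subgroups of index at most $n$. They act specially, and every isomorphism, standard or internal, takes one to the other.

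Let $\Sigma$ be the sentence asserting that an isomorphism as in Theorem~\ref{B} exists. We claim that $\Sigma$ is true as soon as it holds in some model of $\mathsf T$. Passing to an elementary extension, we may assume that the model is $\aleph_1$--saturated.

Among internal isomorphisms matching the tuples, choose $f$ with $\mathbf L(f)$ least. If $L_\G(f)$ were infinite, the subgroups $\langle\mathbf u_i\rangle$ would be elliptic, and Theorem~\ref{short} would contradict minimality. So, after a conjugation, $f$ is a standard homomorphism $\G\to\G'$.

Suppose that $L_{\G'}(f^{-1})$ is infinite. The subgroup $f(\G)\le\G'$ is then elliptic for $f^{-1}$. By Theorem~\ref{short}, some automorphism of $\s\G'$ is inner on $f(\G)$ and changes $\mathbf L(f^{-1})$. This is absurd, since $f(\G)$ generates $\s\G'$ internally. So $f^{-1}$ is conjugate to a standard homomorphism $f'$. By Lemma~\ref{transfer}(1), the maps $f'f$ and $ff'$ are inner automorphisms of $\G$ and $\G'$, and $f(\mathbf u_i)$ is conjugate to $\mathbf u_i'$ in $\G'$. This proves the claim.

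If $\Sigma$ is false, it therefore fails in all models of $\mathsf T$, and $\mathsf T$ proves $\neg\Sigma$ by the completeness theorem. The algorithm searches in parallel for an isomorphism, with its inverse and the conjugators, and for a proof of $\neg\Sigma$ in $\mathsf T$. One of the two searches terminates, and its answer is correct because $\mathsf T$ is sound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Non-positively curved cube complexes are aspherical, so the first statement follows from Theorem~\ref{A}. The abelianisation of a right-angled Artin or Coxeter group determines the number of vertices of its graph. This leaves finitely many candidates to test, and they all lie in $\mc V$.
\end{proof}

\appendix
\section{Shortening splittings over finite groups}\label{app}

We prove an effective version of the free-product estimate in \cite[Appendix~A]{F1} that allows finite edge groups. The folding argument is in the spirit of \cite{SW}. Vertex groups of splittings over finite groups of a group in $\mc V$ are convex-cocompact (apply \cite[Section~2.1.3]{F3} to a special subgroup), so they lie in $\mc V$.

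\begin{prop}\label{fold}
Let $Q,Q'\in\mc V$, and let $S$ be a cocompact $Q$--tree with finite edge groups. There are a standard $\kappa$ and finitely many standard automorphisms of $Q$, inner on the vertex groups of $S$, with the following property. Let $f\colon\s Q\to\s Q'$ be an internal isomorphism, and let $m\geq1$ satisfy $L_V(f)\le m$ for representatives $V$ of the vertex groups. Then some internal product $\varphi$ of these automorphisms has $L_Q(f\varphi)\le\kappa m$.
\end{prop}
\begin{proof}
All implicit constants are standard and depend only on $Q$, $Q'$ and $S$. We may assume that $S$ is reduced and is not a point. We will pass to a tree with more elliptic elements, whose vertex groups still have length $O(m)$.

\smallskip
{\bf Step 1.} \emph{A finite list of trees.}
Call a tree \emph{nearly reduced} if at most three elementary collapses make it reduced. Reduced trees in the deformation space of $S$ are connected by slide moves \cite[Theorem~7.2]{GL}. Up to automorphisms that are inner on vertex groups, this space has finitely many nearly reduced trees, since vertex groups have finitely many conjugacy classes of finite subgroups.

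An elementary expansion of a given tree is specified by a finite subgroup of a vertex group, and by elements conjugating some edge groups into it. There are finitely many choices up to Dehn twists by centralisers of edge groups. By Lemma~\ref{transfer}(1), $\mathfrak M$ sees the same choices and the same generators of these centralisers. By internal induction, every internal nearly reduced tree in the deformation space is then the image of a tree from a finite standard list. The automorphism doing this is an internal product of finitely many standard ones that are inner on vertex groups.

\smallskip
{\bf Step 2.} \emph{Folding.}
Let $T$ be a minimal $Q'$--tree without inversions, with finite edge groups and with finite or one-ended vertex groups. Form a geometric $Q'$--space $\mc Z$ by replacing each one-ended vertex with a CAT(0) complex for its group. From now on we argue inside $\mathfrak M$. Let $A_1,\dots,A_k$ represent the vertex groups of $f(\s S)$, with generators moving points $p_i\in\mc Z$ by $O(m)$. By Lemma~\ref{transfer}(3), each one-ended vertex group of $T$ is conjugate into some $A_i$.

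Let $T_i\subseteq T$ be the subtree covered by the $A_i$--translates of paths from $p_i$ to its images under the generators. Enlarge it to contain an edge from each $Q'$--orbit near $p_i$, and all edges at vertices whose infinite stabiliser lies in $A_i$. Call the latter vertices \emph{full}. Then $T_i/A_i$ has $O(m)$ edges. Every other vertex $w$ has finite $A_i$--stabiliser. Let $d_w$ be the diameter of the set of points of $\mc Z$ at which the edges of $T_i$ at $w$ are attached. The sum of the $d_w$ over $A_i$--orbits is $O(m)$.

Consider cocompact $Q'$--trees $W$ with an equivariant map to $T$ taking edges to edges. We ask that $W$ contain equivariant lifts of the $T_i$ whose translates, indexed by the cosets of the $A_i$, pairwise share no edge. Blowing up the vertices of $f(\s S)$ gives such a tree. Choose $W$ with the fewest orbits of edges, and then with the largest edge groups.

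There are distinct translates $T',T''$ containing edges $e',e''$ at a common vertex $w$, whose images are at bounded distance in $\mc Z$. Indeed, if $W\to T$ is not injective, then two adjacent edges have the same image. Folding them would simplify $W$, unless two edges at their common vertex have the same image and lie in distinct translates. If $W=T$, the translates cover $T$, and two of them meet at a vertex with finite stabiliser.

Let $A',A''$ be the stabilisers of $T',T''$, and let $z\in\mc Z$ be the point where $e'$ is attached. Separate the translates by blowing up each vertex of $W$ to a star. Then collapse each translate, and each edge with infinite stabiliser. The result lies in the deformation space of $f(\s S)$.

If $w$ has infinite stabiliser, it is a full vertex of some translate, and we may take this translate to be $T''$. Then $T'$ and $T''$ have become adjacent. Otherwise they are both adjacent to $w$. In that case, expand $w$ so that they are adjacent to a new vertex with finite group $F_0$. This group is generated by the two edge groups and, if the edges lie in one orbit, by an element taking one to the other.

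Collapsing other edges gives a nearly reduced tree, containing a path of length at most two from $T'$ to $T''$. The edge groups of this path, and the group $F_0$, move $z$ by $O(m)$, since $d_w=O(m)$ and finite subgroups have bounded order. By Step~1, after precomposing $f$ we may assume that the tree and the path are images of standard ones from a finite list.

\smallskip
{\bf Step 3.} \emph{Twisting.}
Let $p\in\mc Z$ be the translate of the relevant $p_i$ that the generators of $A'$ now move by $O(m)$. Let $F\le A'$ be the group of the first edge of the path. Its elements are standard words in these generators, so $F$ fixes points within $O(m)$ of $p$ and of $z$. The geodesic between these points is fixed by $F$ and lies over $T'$.

If an element of $Z_{A'}(F)$ takes one cell of $T'$ along this geodesic to another, we use it to cut out the part in between. Afterwards, each orbit of edges or of non-full vertices is visited boundedly often. At a full vertex, we use the centraliser of $F$ in the vertex group to make the passage bounded. So some element of $Z_{A'}(F)$ carries $p$ to within $O(m)$ of $z$. The same holds at the other end of the path.

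Apply the corresponding Dehn twists, one for each orbit of ends of the path. Then collapse the orbits of its edges. The new vertex group is generated by $A'$, $A''$, $F_0$ and possibly a stable letter, and its standard generators now move $z$ by $O(m)$.

\smallskip
{\bf Step 4.} \emph{Conclusion.}
Since $S$ is reduced and $T'\ne T''$, the new vertex group was not elliptic. So the free factor system induced on a torsion-free finite-index subgroup of $Q$ has grown. This can happen only a bounded number of times, and there are finitely many standard possibilities at each stage. The procedure ends when the tree is a point, which proves the proposition.
\end{proof}

\end{document}
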